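\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{atheo}{Theorem}[section]
\newtheorem{alem}[atheo]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\one}{\mathbf{1}}

\title{A local Ising model of self-organized criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We look for a model of self-organized criticality, built on the
nearest-neighbour Ising model, in which every rule is local and no
parameter is tuned. We couple the Glauber dynamics on $\Z^d$ with three
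discrete heat equations, which give a temperature to each site. One of them
uses two auxiliary dimensions. These equations involve neither the size of
the system, nor a small rate, nor the coupling constant of the spins. For
every $d\geq2$ and for an open set of feedback functions, we prove that the
temperature converges to the critical temperature and that the spins
converge to the critical Gibbs measure. This holds on the whole lattice as
time goes to infinity, from any spin configuration, and also in the
stationary state of a large open box.
\end{abstract}

\section{Introduction}

An equilibrium system is critical only when its temperature has been
adjusted with great precision. Bak, Tang and Wiesenfeld~\cite{BTW} proposed
that some dynamical systems perform this adjustment by themselves, and they
named the phenomenon self-organized criticality (SOC). Rigorous results on
the classical models of SOC are mostly recent; see~\cite{HJJM} for activated
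random walks and~\cite{Henard} for the Bak--Sneppen model.

Sornette~\cite{Sor} suggested that an ordinary critical point can be made
attractive by letting the configuration act on the control parameter. Cerf
and Gorny~\cite{CG} turned this idea into a theorem for the generalized
Ising Curie--Weiss model. They replaced the temperature by
$(x_1^2+\cdots+x_n^2)/n$ and obtained the critical fluctuations, of order
$n^{3/4}$. Their model was later extended to more general spins~\cite{GV},
to a Langevin dynamics~\cite{Gor} and to interactions of diverging
range~\cite{For2}. It relies on the mean-field formula for the critical
temperature. For short-range interactions, the closest results are those of
Cerf and Forien~\cite{CF} on percolation and of Forien~\cite{For1} on the
planar Ising model. In~\cite{For1}, the temperature of a box of side $n$ is
replaced by $n^{-2a}(\sum_x\sigma_x)^2$, and it concentrates around the
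critical value when $81/41<a<2$. This model is static, its feedback uses all
the spins at once, and the size of the box enters its definition. Pruessner
and Peters~\cite{PP} studied numerically a dynamical version of Sornette's
idea, with a global feedback and with rates which vanish as powers of the
size.

These features are common to the whole subject. Dickman, Mu\~noz, Vespignani
and Zapperi~\cite{DMVZ} observed that the usual models of SOC need either a
supervisor who watches the entire system, or a rate which is tuned to zero.
In the sandpile, for instance, a grain is added only when all the topplings
are over. Our purpose is to drive the nearest-neighbour Ising model to its
critical point, in any dimension, with neither of these two devices.

Let us recall a few facts about the Ising model on $\Z^d$, $d\geq2$, with
coupling constant $J>0$. At temperature $T$, we denote by $\mu_T^+$ and
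$\mu_T^-$ its plus and minus states and we set $m(T)=\mu_T^+(\sigma_0)$.
There exists a critical temperature $T_c$ such that $m(T)>0$ if and only if
$T<T_c$. At $T_c$ the Gibbs measure is unique, and we denote it by $\mu_c$.
No formula for $T_c$ is known when $d\geq3$.

The magnetization is a poor signal for a thermostat. It vanishes
continuously at $T_c$, so its target value has to be tuned to zero. We would
rather have an observable which \emph{jumps} at $T_c$. Let $P_r$ be the heat
semigroup on $\Z^d$, and consider
\[
u(x,t)=\int_0^{\infty}k_r\,P_r\sigma(x,t-r)\,dr,
\qquad k_r\sim\frac1{4\pi r}\quad\text{as }r\to\infty .
\]
This is a sum of block averages of the spins, with the same weight for each
dyadic scale. At equilibrium with $T\geq T_c$, the average $P_r\sigma$
decays like a power of $r$, even at $T_c$. The mean of $|u|$ is then bounded
by a constant $K$ which does not depend on $T$. In a pure phase with
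$T<T_c$, the average tends to $\pm m(T)$ and the integral diverges, however
small $m(T)$ may be. Thus \emph{any} large enough target value for $|u|$
points exactly to $T_c$.

Now $u$ can be produced by local rules. If $k_r$ is the return probability
of the planar random walk, then $u$ is the trace on $\Z^d$ of the solution
of the heat equation on $\Z^d\times\Z^2$ whose sources are the spins. It
remains to convert $u$ into a temperature. As in~\cite{CG}, we use a
self-normalized quantity. Each site produces heat at rate $q(u)$ and heat
capacity at rate $1$, both diffuse, and the temperature is their ratio. Our
model is therefore the Glauber dynamics at the local temperature $T=S/C$,
where
\[
\partial_tU=\Delta_{d+2}U+\sigma\one_{\Z^d\times\{0\}},\qquad
\partial_tS=\Delta_d S+q(u),\qquad
\partial_tC=\Delta_d C+1,
\]
and $u$ is the restriction of $U$ to $\Z^d\times\{0\}$.

Our main results (Theorems~\ref{thLattice} and~\ref{thBox}) state that, if
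$q$ is small and flat near $0$ and large at infinity, then
\[
T(x,t)\longrightarrow T_c\qquad\text{and}\qquad
\sigma(t)\overset{\mathcal L}{\longrightarrow}\mu_c .
\]
The limit is taken as $t\to\infty$ on the whole lattice, or as $n\to\infty$
in the stationary state of an open box of size $n$. The conditions on $q$
are two strict inequalities, so criticality survives every small change of
$q$. Moreover a single function $q$ serves for an arbitrarily wide interval
of values of $J$: the thermostat does not contain $T_c$, it finds it. To our
knowledge, this is the first proof that strictly local rules, with fixed
rates, bring a short-range Ising model to its critical state.

The model has its limits. It needs two auxiliary dimensions, and it uses
conservative transport, as the sandpile does. A slow time scale is present
in the final state, because $C$ becomes large, although no such scale is
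written in the rules. Finally, our convergence is local and comes with no
rate.

The main difficulty lies below $T_c$. There, very little is known about the
relaxation of the Glauber dynamics, and domains of opposite signs might
cancel each other in $u$. The new ingredient is an energy inequality for $U$
(Lemma~\ref{lemEnergy}) which limits these cancellations. It implies that,
whatever the arrangement of the domains and for every $A>0$,
\[
|u|>A\quad\text{on at least one third of any macroscopic region colder
than }T_c .
\]
Several other tools are borrowed. We identify local equilibria with Holley's
theorem~\cite{Holley}, in the manner of hydrodynamic limits~\cite{GPV}.
Above $T_c$ we use the monotone comparison with finite boxes, as
in~\cite{AH}. Producing a long-range kernel by adding dimensions is a
classical device; see~\cite{CS}. The picture of a macroscopic equation which
is singular at the critical point goes back to the singular diffusions
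of~\cite{CCGS}.

The model is defined in Section~\ref{secModel}. Section~\ref{secThm}
contains the theorems and the plan of their proof, which occupies
Sections~\ref{secComp}--\ref{secProof}. The known results that we use are
gathered in two appendices.

\section{The model}\label{secModel}

Let $d\geq2$, $J>0$ and $B_n=\{x\in\Z^d:|x|_\infty<n\}$. The system lives on
$\Lambda\times\Gamma$, where either $\Lambda=\Z^d$ and $\Gamma=\Z^2$, or
$\Lambda=B_n$ and $\Gamma=\{z\in\Z^2:|z|_\infty<n\}$. Every function is
extended by $0$ outside its domain. Thus, in a box, the spins have free
boundary conditions and the fields escape through the boundary. We write
$\Delta F(x)=\sum_{y\sim x}(F(y)-F(x))$ for the Laplacian in the variable
$x\in\Z^d$, and $\Delta'$ for the Laplacian in the variable $z\in\Z^2$.

Let $q:\R\to[q_-,q_+]$ be a Lipschitz function, with $0<q_-\leq q_+<\infty$.
A state of the system consists of spins $\sigma\in\{-1,1\}^\Lambda$, a real
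field $U$ on $\Lambda\times\Gamma$, and two fields $S,C$ on $\Lambda$. We
set $u(x,t)=U(x,0,t)$ and $T=S/C$. The fields obey
\begin{equation}\label{eqFields}
\partial_tU=(\Delta+\Delta')U+\sigma\one_{\{z=0\}},\qquad
\partial_tS=\Delta S+q(u),\qquad \partial_tC=\Delta C+1 .
\end{equation}
Each site $x$ has a Poisson clock of rate $1$, and each ring carries an
independent mark, uniform on $[0,1]$. When the clock rings at time $t$, the
spin at $x$ becomes $+1$ if the mark is less than
\begin{equation}\label{eqRule}
\frac12\Bigl(1+\tanh\Bigl(\frac{J}{T(x,t)}\sum_{y\sim x}\sigma(y,t^-)
\Bigr)\Bigr),
\end{equation}
and it becomes $-1$ otherwise. We denote by $\cF_t$ the past of the process
up to time $t$. If the temperature were a constant $T$, then~\eqref{eqRule}
would be the usual heat-bath dynamics, whose generator we denote by $\cL_T$.

In a box, we may start from any state with $S,C>0$. On the whole lattice, we
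start from $U=S=C=0$ and from an arbitrary spin configuration. The
temperature is then defined for $t>0$, and it is a weighted average of past
values of $q(u)$. The process is obtained by Picard iteration. Indeed, given
an adapted spin trajectory, we compute its fields by~\eqref{eqFields} and a
new trajectory by~\eqref{eqRule}. Suppose that two trajectories differ at
any given site before time $s$ with probability at most $D(s)$. Since $q$
and~\eqref{eqRule} are Lipschitz, their images differ at a given site before
time $t$ with probability at most $c\int_0^tD(s)\,ds$, where $c$ is uniform
on bounded time intervals. This gives existence and uniqueness.

\section{Convergence theorems}\label{secThm}

Let $K$ be the constant defined in~\eqref{eqK} below. It depends only on
$d$. We assume from now on that
\begin{equation}\label{eqHyp}
q(0)+K\Lip(q)\;<\;T_c\;<\;\frac13\liminf_{|u|\to\infty}q(u).\tag{H}
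\end{equation}
For instance, let $0<J_-<J_+$. Since $2J<T_c\leq2dJ$, the function
\[
q(u)=\min\bigl(J_-(1+|u|/K),\,7dJ_+\bigr)
\]
satisfies~\eqref{eqHyp} for all $J\in[J_-,J_+]$. Our first theorem concerns
the whole lattice.

\begin{theo}\label{thLattice}
Let $d\geq2$, $\Lambda=\Z^d$, and suppose that~\eqref{eqHyp} holds. For
every $x\in\Z^d$, as $t\to\infty$, the temperature $T(x,t)$ converges in
probability to $T_c$. Moreover the law of $\sigma(\cdot,t)$ converges weakly
to $\mu_c$. Both convergences are uniform in the initial spin configuration.
\end{theo}

In a box, the process has a unique stationary law $\pi_n$, which attracts
every initial state (Proposition~\ref{propErg}). Our second theorem says
that this law is critical in the bulk.

\begin{theo}\label{thBox}
Let $d\geq2$, $\delta\in(0,1)$, and suppose that~\eqref{eqHyp} holds. Under
$\pi_n$,
\[
\max_{|x|_\infty\leq(1-\delta)n}|T(x)-T_c|
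\underset{n\to\infty}{\longrightarrow}0\qquad\text{in probability.}
\]
If $|x_n|_\infty\leq(1-\delta)n$, then the law of $\sigma(x_n+\cdot)$ under
$\pi_n$ converges weakly to $\mu_c$.
\end{theo}

As a consequence, the model has critical correlations and critical
fluctuations. We state this on the whole lattice.

\begin{cor}\label{corFluct}
In the setting of Theorem~\ref{thLattice}, the limit
$G(x)=\lim_{t\to\infty}\E[\sigma(0,t)\sigma(x,t)]$ exists. It tends to $0$
at infinity, and $\sum_xG(x)=\infty$. If $d=2$, there exists a scale
$\ell(t)\to\infty$ such that, for every smooth compactly supported $f$,
\[
\frac1{\ell(t)^{15/8}}\sum_{x\in\Z^2}f\Bigl(\frac x{\ell(t)}\Bigr)\sigma(x,t)
\;\underset{t\to\infty}{\overset{\mathcal L}{\longrightarrow}}\;\Phi(f),
\]
where $\Phi$ is the conformally covariant magnetization field of the
critical planar Ising model.
\end{cor}

\begin{proof}
We have $G(x)=\mu_c(\sigma_0\sigma_x)$, so the first claims follow from
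Theorem~\ref{thA}(d). By Theorem~\ref{thLattice}, if the integer $\ell(t)$
grows slowly enough, the total variation distance between the law of
$\sigma(\cdot,t)$ and $\mu_c$, both restricted to $B_{\ell(t)^2}$, tends to
$0$. Under $\mu_c$, the stated convergence is the theorem of Camia, Garban
and Newman~\cite{CGN}.
\end{proof}

\begin{prop}\label{propErg}
In a box, the process has a unique stationary law $\pi_n$. This law has
compact support, and the process converges in law to it from any initial
state.
\end{prop}

\begin{proof}
Along any trajectory the fields stay bounded, and $S,C$ stay bounded away
from $0$. We drive two copies with the same clocks and marks. In each unit
time interval, with probability bounded from below, all the clocks ring and
all the marks are so small that both copies end with all their spins equal
to $+1$. As long as the spins agree, the difference between the two fields
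$U$ decays exponentially, and so do the differences for $S$, $C$ and $T$.
After a time $r$, a first disagreement thus appears at rate at most
$ce^{-r/c}$. With probability bounded from below, it never appears.
Repeating this trial, we see that almost surely the spins eventually agree
forever, and the differences of the fields tend to $0$. The same coupling
shows that the process is Feller, so a stationary law with compact support
exists by the Krylov--Bogolyubov argument. The coupling gives uniqueness and
convergence.
\end{proof}

Let us explain the strategy. On the space scale $n$ and the time scale
$n^2$, the temperature is a regular function, and for every constant
$\theta$,
\begin{equation}\label{eqW}
(\partial_t-\Delta)\bigl(C(T-\theta)\bigr)=q(u)-\theta .
\end{equation}
Suppose that the local average of $q(u)$ is at least $T_c$ wherever $T<T_c$,
and at most $T_c$ wherever $T>T_c$. Then the maximum principle leaves only
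one possibility, namely $T=T_c$. We make this precise in
Section~\ref{secComp}. In Section~\ref{secLoc} we show that the spins are
locally in a pure phase. We treat the cold regions in Section~\ref{secCold}
and the hot regions in Section~\ref{secHot}. This order matters: $u$ has a
long memory, and we need to know that it remembers no cold region.

\section{Regularity of the temperature and comparison principle}
\label{secComp}

We prove the two theorems together, with a large integer $n$ and in one of
the following settings.
\begin{itemize}
\item[(I)] $\Lambda=\Z^d$, the initial spins may depend on $n$, and
$\cO=\R^d\times(0,\infty)$.
\item[(II)] $\Lambda=B_n$, the process is stationary and indexed by
$t\in\R$, and $\cO=(-1,1)^d\times\R$.
\end{itemize}
For a compact set $\cK\subset\cO$, we put
$\cK_n=\{(x,t)\in\Lambda\times\R:(x/n,t/n^2)\in\cK\}$. Our aim is to prove
that, for every such $\cK$,
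\begin{equation}\label{eqAim}
\sup_{\cK_n}|T-T_c|\underset{n\to\infty}{\longrightarrow}0
\qquad\text{in probability.}
\end{equation}
The letter $c$ denotes constants which may depend on $d,J,q$ and on the
compact sets at hand, but not on $n$. Estimates are claimed for $n$ large
enough.

Let $P_r=e^{r\Delta}$ be the heat semigroup on $\Lambda$, with kernel
$p_r(x,y)$, and let $k_r(z)$ be the heat kernel on $\Gamma$ from $0$ to $z$.
A bar denotes the same objects on the whole lattice. We have
\begin{equation}\label{eqDuh}
U(x,z,t)=\int_0^\infty k_r(z)\,P_r\sigma(x,t-r)\,dr,\qquad
S(x,t)=\int_0^\infty P_r\bigl(q(u)\bigr)(x,t-r)\,dr,
\end{equation}
and $C$ is given by the formula for $S$ with $1$ in place of $q(u)$. In
setting (I), all the sources are taken to be $0$ at negative times. In
particular $C$ is deterministic and $q_-\leq T\leq q_+$.

\begin{lem}\label{lemReg}
For every trajectory and all $(x,t),(x',t')\in\cK_n$, we have
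\begin{gather*}
|T(x,t)-T(x',t')|\leq\frac cn\bigl(|x-x'|+\sqrt{|t-t'|}\bigr),\qquad
|\partial_tT(x,t)|\leq\frac cn,\\
|u(x,t)-u(x',t)|\leq c|x-x'|,\qquad \sum_zU(x,z,t)^2\leq cn^2 .
\end{gather*}
The first bound also holds for $C/n^2$, and $1/c\leq C/n^2\leq c$ on
$\cK_n$.
\end{lem}

\begin{proof}
We may insert a factor $ce^{-r/(cn^2)}$ when we bound the integrands
in~\eqref{eqDuh} or their gradients. In setting (I) this is because
$r\leq t\leq cn^2$. In setting (II) it follows from Lemma~\ref{lemB}(c) and
$P_r=P_{r/2}P_{r/2}$. By Lemma~\ref{lemB}(b), at every site,
\[
|\nabla S|\leq c\int_0^\infty\frac{e^{-r/(cn^2)}}{\sqrt{1+r}}\,dr\leq cn,
\]
and hence $|\partial_tS|\leq cn$. For $0\leq h\leq cn^2$, we have
$S(\cdot,t+h)=P_hS(\cdot,t)+O(h)$, so Lemma~\ref{lemB}(d) gives
$|S(x,t+h)-S(x,t)|\leq cn\sqrt h$. The same bounds hold for $C$. Now $C=t$
in setting (I), and $C$ is the mean exit time of the random walk from $B_n$
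in setting (II). Thus $C$ is of order $n^2$ on $\cK_n$, and the bounds on
$T=S/C$ follow. Finally $k_r(z)\leq c/(1+r)$. Therefore
$|\nabla u|\leq c\int_0^\infty(1+r)^{-3/2}dr$, and
\[
\|U(x,\cdot,t)\|_{\ell^2}\leq
c\int_0^\infty\|k_r\|_{\ell^2}\,e^{-r/(cn^2)}dr\leq
c\int_0^\infty\frac{e^{-r/(cn^2)}}{\sqrt{1+r}}\,dr\leq cn.\qedhere
\]
\end{proof}

A \emph{test function} is a continuous function $\varphi\geq0$ with compact
support in $\cO$. For a random field $F$, we define
\[
\langle F\rangle_\varphi=\frac1{n^{d+2}}\sum_{x}\int
\varphi\Bigl(\frac xn,\frac t{n^2}\Bigr)F(x,t)\,dt,\qquad
\|F\|_\varphi=\limsup_{n\to\infty}\E\langle|F|\rangle_\varphi .
\]
It is enough to prove~\eqref{eqAim} along a subsequence of any given
subsequence. By compactness, we may thus assume two things. First, $C/n^2$
converges locally uniformly, in the rescaled variables, to a continuous
function $\gamma$ on $\cO$. Second, for each test function $\varphi$, there
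is a finite measure $\nu_\varphi$ on $[q_-,q_+]\times\{-1,1\}^{\Z^d}$ such
that, for every $F$ which is continuous and local in its second variable,
\begin{equation}\label{eqNu}
\E\bigl\langle F\bigl(T(x,t),\sigma(x+\cdot,t)\bigr)\bigr\rangle_\varphi
\underset{n\to\infty}{\longrightarrow}\nu_\varphi(F).
\end{equation}

\begin{lem}\label{lemComp}
Let $\theta>0$, $s\in\{-1,1\}$ and $\omega=(s(T-\theta))_+$. Suppose that,
for every test function $\varphi$,
\[
\limsup_{n\to\infty}\E\bigl\langle s\,\omega\,(q(u)-\theta)
\bigr\rangle_\varphi\leq0 .
\]
Then $\sup_{\cK_n}\omega$ converges to $0$ in probability, for every compact
$\cK\subset\cO$.
\end{lem}

\begin{proof}
Let $W=C\omega$. The map $v\mapsto(sv)_+^2$ is convex, so~\eqref{eqW}
implies that
\[
(\partial_t-\Delta)W^2\leq2sW(q(u)-\theta).
\]
We define $\varphi_0(y,\tau)=\exp(-|y|_1-(2d+1)\tau)$ in setting (I), and
$\varphi_0(y,\tau)=e^{-|\tau|}\prod_i\cos(\pi y_i/2)$ in setting (II). Since
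$\cosh(1/n)-1\leq n^{-2}\leq1-\cos(\pi/2n)$, the function
$\phi(x,t)=\varphi_0(x/n,t/n^2)$ satisfies
$(\partial_t+\Delta)\phi\leq-\phi/n^2$. We multiply the previous inequality
by $\phi$ and we integrate by parts. There is no boundary term, because $W$
vanishes at time $0$ in setting (I), while $W$ and $\phi$ vanish on the
boundary of the box in setting (II). We get
\[
\bigl\langle(W/n^2)^2\bigr\rangle_{\varphi_0}\leq
2\bigl\langle(C/n^2)\,s\,\omega\,(q(u)-\theta)\bigr\rangle_{\varphi_0}.
\]
Here $\omega$ and $q$ are bounded and $C/n^2\leq c(1+|\tau|)$. Up to an
arbitrarily small error, we may thus replace the weight $\varphi_0C/n^2$ on
the right by a test function close to $\varphi_0\gamma$. By hypothesis, the
expectation of the left-hand side tends to $0$. If $\omega\geq\varepsilon$
at some point of $\cK_n$, then Lemma~\ref{lemReg} shows that the left-hand
side is larger than a positive constant depending on $\varepsilon$ and $\cK$
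but not on $n$. This proves the lemma.
\end{proof}

\section{Local equilibrium}\label{secLoc}

For $\ell\geq1$, let $Q_\ell=\{0,\ldots,\ell-1\}^d$ and
\[
\beta_\ell(\eta)=\ell^{-d}\sum_{y\in Q_\ell}\eta_y,\qquad
b_\ell(x,t)=\beta_\ell(\sigma(x+\cdot,t)).
\]
For $z\in\Z^2\setminus\{0\}$, we introduce the potential drop
$V_z(x,t)=u(x,t)-U(x,z,t)$, and
\[
w_z(r)=\bar k_r(0)-\bar k_r(z),\qquad a(z)=\int_0^\infty w_z(r)\,dr .
\]
Thus $a$ is the potential kernel of the planar random walk; see
Lemma~\ref{lemPot}. Unlike $u$, the drop $V_z$ depends mostly on nearby
spins, and it measures the local magnetization.

\begin{prop}\label{propLoc}
For every test function $\varphi$,
\[
\lim_{\ell\to\infty}\bigl\|\,|b_\ell|-m(T)\bigr\|_\varphi=0
\qquad\text{and}\qquad
\lim_{|z|\to\infty}\Bigl\|\frac{|V_z|}{a(z)}-m(T)\Bigr\|_\varphi=0 .
\]
\end{prop}

\begin{proof}
Replacing $\varphi$ by a larger test function, we may assume that it is
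smooth. We write $\nu=\nu_\varphi$. Let $\psi$ be a $C^1$ function of the
temperature and let $f$ be a local function of the spins. By
Lemma~\ref{lemReg}, a shift of $x$ by one step changes $\varphi$ and
$\psi(T)$ by $O(1/n)$. Hence $\nu$ is invariant under the translations of
its second coordinate $\eta$. Next we apply Dynkin's formula to
\[
\varphi(x/n,t/n^2)\,\psi(T(x,t))\,f(\sigma(x+\cdot,t)).
\]
The time derivatives of the first two factors are $O(1/n)$. The temperatures
on the support of $f(\sigma(x+\cdot,t))$ are equal to $T(x,t)+O(1/n)$.
Summing over $x$ and integrating over $t$, we obtain
$\nu(\psi(T)\cL_Tf)=0$.

By Theorem~\ref{thA}(a), for almost every $T$, the conditional law of $\eta$
given $T$ is a convex combination of $\mu_T^+$ and $\mu_T^-$. These two
measures are mixing, and
$\mu_T^\pm(\cL_T\eta_0)=0$. Therefore there exists a random variable
$\bar\eta$, with $|\bar\eta|=m(T)$, such that in $L^1(\nu)$,
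\[
\beta_\ell\underset{\ell\to\infty}{\longrightarrow}\bar\eta,\qquad
\cL_T\beta_\ell\underset{\ell\to\infty}{\longrightarrow}0,\qquad
\bar P_r\eta(0)\underset{r\to\infty}{\longrightarrow}\bar\eta .
\]
Since $m$ is continuous, the first claim follows from~\eqref{eqNu}.

We show next that the phase persists in time. Let $r>0$ be fixed. The
increment $b_\ell(x,t)-b_\ell(x,t-r)$ is the sum of the integral of a drift
and of a martingale increment. The drift is $\cL_T\beta_\ell+O(\ell/n)$, and
the martingale increment has variance at most $4r\ell^{-d}$. A fixed shift
in time does not change $\|\cdot\|_\varphi$. Moreover
$P_r\sigma-\bar P_r\sigma$ tends to $0$ uniformly on $\cK_n$, and
$\bar P_r\eta(0)$ is a uniform limit of local functions. Hence
\[
\bigl\|P_r\sigma(x,t-r)-b_\ell(x,t)\bigr\|_\varphi\leq
\nu\bigl(|\bar P_r\eta(0)-\beta_\ell|\bigr)+r\,\nu\bigl(|\cL_T\beta_\ell|\bigr)
+c\sqrt{r\ell^{-d}} .
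\]
As $\ell\to\infty$, the right-hand side converges to
$\epsilon(r)=\nu(|\bar P_r\eta(0)-\bar\eta|)$. This function is bounded and
it tends to $0$ at infinity. Now
\[
V_z(x,t)=\int_0^\infty\bigl(k_r(0)-k_r(z)\bigr)P_r\sigma(x,t-r)\,dr .
\]
By Lemma~\ref{lemB}(a)--(b) and the semigroup property, we have
$|k_r(0)-k_r(z)|\leq c|z|(1+r)^{-3/2}$. Thus $k_r(0)-k_r(z)$ converges to
$w_z(r)$ in $L^1(dr)$ as $n\to\infty$. Using Fatou's lemma twice, we get
\[
\limsup_{\ell\to\infty}\|V_z-a(z)b_\ell\|_\varphi\leq
\int_0^\infty w_z(r)\epsilon(r)\,dr .
\]
Since $0\leq w_z\leq1$ and $a(z)\to\infty$, this integral is $o(a(z))$.
Together with the first claim, this proves the second one.
\end{proof}

\section{The temperature below $T_c$}\label{secCold}

In a cold region, $V_z$ is large by Proposition~\ref{propLoc}. This does not
prevent $u$ from being small, since the large scales may compensate the
small ones. However, a large drop dissipates energy, and this energy has to
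be supplied by the spins. For $M>0$, let $g(v)=\max(-1,\min(1,v/M))$.

\begin{lem}\label{lemEnergy}
Let $\varphi$ be a smooth test function. There exists $c_\varphi$ such that,
for $\ell\geq1$, $z\neq0$ and $n$ large enough, we have, for every
trajectory and every $M>0$,
\[
\frac M{2a(z)}\Bigl\langle\bigl(g(u)-g(u-V_z)\bigr)^2\Bigr\rangle_\varphi
\leq\bigl\langle g(u)\,b_\ell\bigr\rangle_\varphi
+c_\varphi\,\ell\Bigl(\frac1M+\frac1n\Bigr).
\]
\end{lem}

\begin{proof}
Let $\Psi(v)=\int_0^vg$ and $H(x,t)=\sum_{z'}\Psi(U(x,z',t))$. We have
$0\leq\Psi(v)\leq v^2/(2M)$, so Lemma~\ref{lemReg} gives
$0\leq H\leq cn^2/M$ near the rescaled support of $\varphi$.
By~\eqref{eqFields},
\[
\partial_tH=\sum_{z'}g(U)\Delta U+\sum_{z'}g(U)\Delta'U+g(u)\sigma .
\]
The first sum is at most $\Delta H$, because $\Psi$ is convex. For the
second one, we sum by parts over the edges $e$ of $\Z^2$. Since $g$ is
nondecreasing and $1/M$-Lipschitz, Lemma~\ref{lemPot} yields
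\[
-\sum_{z'}g(U)\Delta'U=\sum_e\nabla_eg(U)\,\nabla_eU
\geq M\sum_e\bigl(\nabla_eg(U)\bigr)^2
\geq\frac M{2a(z)}\bigl(g(u)-g(u-V_z)\bigr)^2 .
\]
Thus the last expression is at most $g(u)\sigma+(\Delta-\partial_t)H$. The
operator $\Delta+\partial_t$ applied to $\varphi(x/n,t/n^2)$ gives
$O(n^{-2})$, so that
$|\langle(\Delta-\partial_t)H\rangle_\varphi|\leq c_\varphi/M$. Finally, by
Lemma~\ref{lemReg}, the function $x\mapsto\varphi(x/n,t/n^2)g(u(x,t))$ is
Lipschitz with constant $c_\varphi(1/M+1/n)$. After a change of the
summation variable, we see that replacing $\sigma$ by $b_\ell$ in
$\langle g(u)\sigma\rangle_\varphi$ costs at most
$c_\varphi\ell(1/M+1/n)$.
\end{proof}

We can now prove the density estimate announced in the introduction.

\begin{prop}\label{propCold}
Let $0<\theta<T_c$ and $A>0$. For every test function $\varphi$,
\[
\limsup_{n\to\infty}\E\Bigl\langle(\theta-T)_+
\Bigl(\one_{\{|u|\leq A\}}-\frac23\Bigr)\Bigr\rangle_\varphi\leq0 .
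\]
\end{prop}

\begin{proof}
By approximation, we may assume that $\varphi$ is smooth. We set
$I=\one_{\{|u|\leq A\}}$ and we fix $\varepsilon>0$. By Lemma~\ref{lemReg}
and the continuity of $m$, we can write $\varphi$ as a finite sum of smooth
test functions $\varphi_i$, such that $T$ and $m(T)$ vary by at most
$\varepsilon$ on the rescaled support of each $\varphi_i$. Let $T_i$ be the
temperature at some fixed point of this support, and let $m_i=m(T_i)$.

We work on the event $\{T_i\leq\theta\}$, where $m_i\geq m(\theta)>0$. Since
Lemma~\ref{lemEnergy} holds for every trajectory and every $M$, we can apply
it to $\varphi_i$ with the random value $M=m_ia(z)$. If $|u|\leq A$, then
\[
|g(u)-g(u-V_z)|\geq|g(V_z)|-\frac{2A}M\geq
1-\Bigl|\frac{|V_z|}M-1\Bigr|-\frac{2A}M .
\]
A nonnegative number which is at least $1-h$ has a square at least $1-2h$.
Therefore, at every point,
\[
\frac M{2a(z)}\bigl(g(u)-g(u-V_z)\bigr)^2\geq
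\frac{m_i}2I-\Bigl|\frac{|V_z|}{a(z)}-m_i\Bigr|-\frac{2A}{a(z)} .
\]
On the other hand,
\[
g(u)b_\ell\leq m_i(1-I)+\bigl|\,|b_\ell|-m_i\bigr|+\frac AM .
\]
We have $\frac12I-(1-I)=\frac32(I-\frac23)$, so Lemma~\ref{lemEnergy} gives
\[
\frac32m_i\Bigl\langle I-\frac23\Bigr\rangle_{\varphi_i}\leq
\Bigl\langle2\varepsilon+\Bigl|\frac{|V_z|}{a(z)}-m(T)\Bigr|
+\bigl|\,|b_\ell|-m(T)\bigr|\Bigr\rangle_{\varphi_i}
+c_i\Bigl(\frac{A+\ell}{m(\theta)a(z)}+\frac\ell n\Bigr),
\]
where $c_i$ does not depend on $n$, $z$ or $\ell$. We multiply by
$2(\theta-T_i)_+/(3m_i)$, which is at most $\theta/m(\theta)$, and we take
the expectation. We send successively $n$, $|z|$ and $\ell$ to infinity. By
Proposition~\ref{propLoc},
\[
\limsup_{n\to\infty}\E\Bigl[(\theta-T_i)_+
\Bigl\langle I-\frac23\Bigr\rangle_{\varphi_i}\Bigr]\leq
\frac{2\theta\varepsilon}{m(\theta)}\int\varphi_i .
\]
Replacing $T_i$ by $T$ costs at most $\varepsilon\int\varphi_i$. It remains
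to sum over $i$ and to send $\varepsilon$ to $0$.
\end{proof}

\begin{cor}\label{corCold}
For every compact $\cK\subset\cO$, $\sup_{\cK_n}(T_c-T)_+$ converges to $0$
in probability. Moreover $\|b_\ell\|_\varphi\to0$ as $\ell\to\infty$, for
every test function $\varphi$.
\end{cor}

\begin{proof}
By~\eqref{eqHyp}, there exists $A$ such that $q(v)\geq3T_c$ for $|v|>A$. For
$\theta<T_c$, we then have
\[
\theta-q(u)\leq T_c-3T_c\one_{\{|u|>A\}}
=3T_c\Bigl(\one_{\{|u|\leq A\}}-\frac23\Bigr).
\]
By Proposition~\ref{propCold}, Lemma~\ref{lemComp} applies with $s=-1$. This
proves the first claim. Since $m$ is continuous and vanishes on
$[T_c,\infty)$, it follows that $\|m(T)\|_\varphi=0$. The second claim is
then a consequence of Proposition~\ref{propLoc}.
\end{proof}

\section{The temperature above $T_c$}\label{secHot}

About $\log n$ dyadic scales contribute to $u$. To bound $u$ in a hot
region, we thus need to approach equilibrium with an error $o(1/\log n)$.
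For this we compare our dynamics with a dynamics at a frozen temperature. We
write $\mu_T$ for the unique Gibbs measure at a temperature $T\geq T_c$.

Let $s$ be a time and $t_0\geq1$, with $s>t_0$ in setting (I). Let
$T_*\in[T_c,q_+]$ be $\cF_{s-t_0}$-measurable. We denote by $\eta$ the
heat-bath dynamics on $\Z^d$ at temperature $T_*$, started at time $s-t_0$
from a fresh sample of $\mu_{T_*}$. It is driven by the clocks and marks of
our process, completed outside $\Lambda$ by independent ones. Given
$\cF_{s-t_0}$, the law of $\eta(\cdot,s)$ is $\mu_{T_*}$.

\begin{lem}\label{lemFreeze}
Let $j\geq1$, $\delta>0$ and $y+B_{j+1}\subset\Lambda$. Let $\mathcal A$ be
the event that $|T-T_*|\leq\delta$ on $(y+B_j)\times[s-t_0,s]$. Then
\[
\Pp\bigl(\mathcal A,\ \sigma(y,s)\neq\eta(y,s)\,\big|\,\cF_{s-t_0}\bigr)
\leq\mu^+_{B_j,T_*}(\sigma_0)
+2\bigl(1-e^{-cj^d}\bigr)^{\lfloor t_0\rfloor}+cj^dt_0\delta .
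\]
\end{lem}

\begin{proof}
At temperature $T_*$, the threshold~\eqref{eqRule} takes finitely many
values. On $\mathcal A$, it is changed by at most $c\delta$ when $T_*$ is
replaced by $T$. The probability that some mark in
$(y+B_j)\times[s-t_0,s]$ falls within $c\delta$ of one of these values is at
most $cj^dt_0\delta$. If this does not happen and $\mathcal A$ occurs, then
$\sigma$ follows the rule at temperature $T_*$ in this region.

Let $\xi^\pm$ be the dynamics in $y+B_j$ at temperature $T_*$, with initial
and boundary spins all equal to $\pm1$, and with the same clocks and marks.
By monotonicity, $\sigma$ and $\eta$ both lie between $\xi^-$ and $\xi^+$.
By symmetry, the conditional probability that $\xi^+(y,s)\neq\xi^-(y,s)$ is
the conditional mean of $\xi^+(y,s)$. In each unit time interval, with
probability at least $e^{-cj^d}$, all the spins of $y+B_j$ are set to $+1$
whatever their previous values. After such an interval, $\xi^+$ coincides
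with the stationary dynamics with plus boundary condition. This gives the
first two terms.
\end{proof}

By Theorem~\ref{thA}(d), there exists $K_0$, depending only on $d$, such
that
\[
\forall T\geq T_c\quad\forall\ell\geq1\qquad
\mu_T(|\beta_\ell|)\leq\mu_T(\beta_\ell^2)^{1/2}\leq K_0\,\ell^{-1/8}.
\]

\begin{lem}\label{lemBlock}
Let $\theta>T_c$, let $\cK\subset\cO$ be compact and let $t_0=n^{1/4}$.
There exists $\delta_n=o(1/\log n)$ such that, for $(y,s)\in\cK_n$ and
$\ell\leq n^{1/4}$, on the event $\{T(y,s-t_0)\geq\theta\}$,
\[
\E\bigl[\,|b_\ell(y,s)|\,\big|\,\cF_{s-t_0}\bigr]\leq
K_0\,\ell^{-1/8}+\delta_n .
\]
\end{lem}

\begin{proof}
We apply Lemma~\ref{lemFreeze} at each site of $y+Q_\ell$, with
$T_*=\max(T_c,T(y,s-t_0))$, $j=\lfloor(\log n)^{1/(2d)}\rfloor$ and
$\delta=cn^{-3/4}$. On the event considered, $\mathcal A$ always occurs by
Lemma~\ref{lemReg}. By Theorem~\ref{thA}(c), the first error term is at most
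$c\exp(-(\log n)^{1/(2d)}/c)$, where $c$ depends on $\theta$. The other two
are $O(n^{-1/3})$. Thus $b_\ell(y,s)$ differs from the corresponding block
average of $\eta$ by $o(1/\log n)$ in conditional mean.
\end{proof}

By Lemma~\ref{lemB}(a)--(b), there exist $K_1$ and $K_2$, depending only on
$d$, such that
\begin{equation}\label{eqK12}
|P_r\sigma-P_rb_\ell|\leq\frac{K_1\,\ell}{\sqrt{1+r}},\qquad
k_r(0)\leq\frac{K_2}{1+r}.
\end{equation}
The constant of hypothesis~\eqref{eqHyp} is
\begin{equation}\label{eqK}
K=32\,K_2\,(2K_0+K_1).
\end{equation}
It is essential that $K$ does not depend on the distance to $T_c$.

\begin{prop}\label{propHot}
Let $\theta>T_c$. For every compact $\cK\subset\cO$,
\[
\limsup_{n\to\infty}\ \sup_{(x,t)\in\cK_n}
\E\bigl[(T(x,t)-\theta)_+\,(|u(x,t)|-K)\bigr]\leq0 .
\]
\end{prop}

\begin{proof}
Let $(x,t)\in\cK_n$, $\omega=(T(x,t)-\theta)_+$ and $\kappa\in(0,1)$. All
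the estimates below are uniform in $(x,t)$. We write $u(x,t)=u'+u''$, where
$u'$ and $u''$ are the contributions of $r\leq\kappa n^2$ and of
$r>\kappa n^2$ in~\eqref{eqDuh}.

Let us first consider $u'$. We keep $t_0=n^{1/4}$. We claim that, for
$y\in\Lambda$, $r\geq0$ and $\ell\leq n^{1/4}$,
\begin{equation}\label{eqOm}
\E\bigl[\omega\,|b_\ell(y,t-r)|\bigr]\leq K_0\,\ell^{-1/8}\,\E[\omega]
+c\delta_n+\frac cn\bigl(|x-y|+\sqrt{r+t_0}\bigr),
\end{equation}
where $\delta_n$ is given by Lemma~\ref{lemBlock} for a compact
neighbourhood $\cK'$ of $\cK$. If one of the points $(y,t-r)$ and
$(y,t-r-t_0)$ lies outside $\cK'_n$, then the last term is larger than $q_+$
for $c$ large enough, and the claim is obvious. Otherwise, let
$\omega'=(T(y,t-r-t_0)-\theta)_+$. By Lemma~\ref{lemReg}, $|\omega-\omega'|$
is bounded by a term of the same form as the last term of~\eqref{eqOm}. The
weight $\omega'$ is $\cF_{t-r-t_0}$-measurable, and it vanishes outside the
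event of Lemma~\ref{lemBlock}. We replace $\omega$ by $\omega'$, we apply
that lemma and we come back to $\omega$. This proves~\eqref{eqOm}.

We now choose $\ell=\lfloor\min(1+r,n)^{1/4}\rfloor$. We
multiply~\eqref{eqOm} by $p_r(x,y)$, we sum over $y$, and we
use~\eqref{eqK12} and Lemma~\ref{lemB}(a). We obtain
\[
\E\bigl[\omega\,|P_r\sigma(x,t-r)|\bigr]\leq
\frac{2K_0+K_1}{(1+r)^{1/32}}\,\E[\omega]
+c\bigl(\delta_n+n^{-1/32}\bigr)+\frac{c\sqrt r}n .
\]
Integrating against $k_r(0)\leq K_2/(1+r)$ over $[0,\kappa n^2]$, we get
\begin{equation}\label{eqU1}
\E[\omega|u'|]\leq K\,\E[\omega]+c\bigl(\delta_n+n^{-1/32}\bigr)\log n
+c\sqrt\kappa,
\end{equation}
where $c$ does not depend on $\kappa$.

Let us turn to $u''$. For a fixed $\ell$, inequalities~\eqref{eqK12} give
\[
\E|u''|\leq\int_{\kappa n^2}^\infty\sum_yk_r(0)\,p_r(x,y)\,
\E|b_\ell(y,t-r)|\,dr+\frac{c\,\ell}{n\sqrt\kappa}.
\]
The weight $k_r(0)p_r(x,y)$ is at most $c_\kappa n^{-d-2}$. Moreover, for
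every $\varepsilon>0$, there exists a compact $\cK''\subset\cO$ such that
the points $(y,t-r)\notin\cK''_n$ contribute at most $\varepsilon$ to the
integral. Indeed, in setting (I) we have $r\leq t\leq cn^2$, and the distant
sites are controlled by the second moment in Lemma~\ref{lemB}(a). In setting
(II), the distant times are controlled by Lemma~\ref{lemB}(c). In both
cases, a thin layer along the boundary of $\cO$ has a small volume. If
$\varphi$ is a test function equal to $1$ on $\cK''$, we thus have
\[
\limsup_{n\to\infty}\ \sup_{(x,t)\in\cK_n}\E|u''|\leq
c_\kappa\|b_\ell\|_\varphi+\varepsilon .
\]
By Corollary~\ref{corCold}, we can send $\ell$ to infinity and then
$\varepsilon$ to $0$. Hence $\E|u''|$ tends to $0$. Together
with~\eqref{eqU1}, this shows that the $\limsup$ in the statement is at most
$c\sqrt\kappa$. As $\kappa$ is arbitrary, the proof is finished.
\end{proof}

\section{Proof of Theorems~\ref{thLattice} and~\ref{thBox}}\label{secProof}

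Let $\theta>T_c$. By~\eqref{eqHyp}, we have
\[
q(u)-\theta\leq q(0)+\Lip(q)|u|-T_c\leq\Lip(q)\,(|u|-K).
\]
By Proposition~\ref{propHot}, Lemma~\ref{lemComp} applies with $s=1$. Thus
$\sup_{\cK_n}(T-\theta)_+$ converges to $0$ in probability for every
$\theta>T_c$. Together with Corollary~\ref{corCold}, this
proves~\eqref{eqAim}.

In setting (II), the compact set $\cK=[-1+\delta,1-\delta]^d\times\{0\}$
gives the first claim of Theorem~\ref{thBox}. In setting (I), we take
$n=\lfloor\sqrt t\rfloor$ and $\cK=[-1,1]^d\times[1,4]$. This gives the
first claim of Theorem~\ref{thLattice}. The convergence is uniform, because
the initial spins were allowed to depend on $n$.

It remains to consider the spins. Let $(x_n,s_n)\in\cK_n$ and let $D$ be a
finite subset of $\Z^d$. We apply Lemma~\ref{lemFreeze} at the sites of
$x_n+D$, with $s=s_n$, $T_*=T_c$, and with fixed values of $j$, $t_0$ and
$\delta$. By~\eqref{eqAim}, the probability of $\mathcal A$ tends to $1$.
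Hence the upper limit of the total variation distance between the law of
$\sigma(x_n+\cdot,s_n)$ and $\mu_c$, both restricted to $D$, is at most
\[
|D|\Bigl(\mu^+_{B_j,T_c}(\sigma_0)
+2\bigl(1-e^{-cj^d}\bigr)^{\lfloor t_0\rfloor}+cj^dt_0\delta\Bigr).
\]
We send $\delta$ to $0$, then $t_0$ and $j$ to infinity. The limit is
$|D|\,m(T_c)=0$. Both theorems are proved.\qed

\appendix

\section{General results on the Ising model}

We consider the Ising model on $\Z^d$, $d\geq2$, with Hamiltonian
$-J\sum_{\{x,y\}:x\sim y}\sigma_x\sigma_y$. We denote by $\mu^+_{B_j,T}$ its
Gibbs measure in $B_j$ with plus boundary condition. We refer to~\cite{FV}
for the following standard facts. The measures $\mu^+_{B_j,T}$ converge to
$\mu_T^+$. The states $\mu_T^\pm$ are translation invariant and mixing. The
Gibbs measure is unique when $m(T)=0$. By the Griffiths inequalities, the
spin correlations with plus boundary condition are nonnegative and
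nonincreasing in $T$, and $T_c$ is nondecreasing in $d$. Onsager's value and
the mean-field bound then give $2J<T_c\leq2dJ$.

\begin{atheo}\label{thA}
The following statements hold.
\begin{itemize}
\item[(a)] Let $T>0$ and let $\nu$ be a translation invariant probability
measure on $\{-1,1\}^{\Z^d}$ such that $\nu(\cL_Tf)=0$ for every local
function $f$. Then $\nu$ is a convex combination of $\mu_T^+$ and $\mu_T^-$.
\item[(b)] The function $m$ is continuous and nonincreasing on $(0,\infty)$.
It is positive on $(0,T_c)$ and null on $[T_c,\infty)$.
\item[(c)] For every $\theta>T_c$, there exists $c$ such that
$\mu^+_{B_j,T}(\sigma_0)\leq ce^{-j/c}$ for all $j\geq1$ and $T\geq\theta$.
\item[(d)] There exists $c$, depending only on $d$, such that
$0\leq\mu_T(\sigma_0\sigma_x)\leq c(1+|x|)^{-1/4}$ for all $x$ and
$T\geq T_c$. Moreover $\sum_x\mu_c(\sigma_0\sigma_x)=\infty$.
\end{itemize}
\end{atheo}

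In (a), the measure $\nu$ is invariant for the dynamics, and it is a Gibbs
measure by Holley's theorem~\cite{Holley}; see also Section~IV.5
of~\cite{Liggett}. The translation invariant Gibbs measures were classified
by Bodineau~\cite{Bod}, and Theorem~1 of~\cite{Raoufi} covers all dimensions
and all temperatures. In (b), the continuity away from $T_c$ is Corollary~1
of~\cite{Raoufi}. The continuity at $T_c$ is proved in~\cite{Yang} for $d=2$
and in~\cite{ADS} for $d\geq3$. Point (c) is the sharpness of the phase
transition~\cite{ABF}, in the finite-volume form given in~\cite{DRT},
combined with the monotonicity in $T$. In (d), it is enough to consider
$T=T_c$, where the measure does not depend on $J$. For $d=2$, the exponent
$1/4$ is exact; see for instance~\cite{CHI}. For $d\geq3$, the infrared
bound~\cite{FSS} and the inequalities of~\cite{MMS} give the stronger
estimate $c|x|^{2-d}$. For the divergence of the sum, see~\cite{Simon}.

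\section{Some results on the heat kernel}

Let $D\geq1$. We denote by $\bar p_r$ the kernel of $e^{r\Delta}$ on $\Z^D$.
We denote by $p_r$ either this kernel, or the kernel killed outside the box
$\{|x|_\infty<n\}$ and extended by $0$.

\begin{alem}\label{lemB}
There exists $c$, depending only on $D$, such that for all $r\geq0$:
\begin{itemize}
\item[(a)] $p_r(x,y)\leq\bar p_r(x,y)\leq c(1+r)^{-D/2}$ and
$\sum_y|y-x|^2\,\bar p_r(x,y)=2Dr$.
\item[(b)] For every unit vector $e$,
\[
\sum_y|p_r(x+e,y)-p_r(x,y)|+\sum_y|p_r(x,y+e)-p_r(x,y)|\leq\frac c{\sqrt{1+r}}.
\]
\item[(c)] In the box, $\sum_yp_r(x,y)\leq ce^{-r/(cn^2)}$.
\item[(d)] If $F$ is $1$-Lipschitz on $\Z^D$ and vanishes outside the
domain, then $|P_rF-F|\leq c\sqrt r$.
\end{itemize}
\end{alem}

\begin{proof}
Points (a) and (c), and point (b) on $\Z^D$, are standard random walk
estimates~\cite{LL}. In the box, $p_r(x,y)$ is the alternating sum of
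$\bar p_r(x,y')$ over the images $y'$ of $y$ by reflections in the faces.
Distinct edges of the box have distinct images, so (b) follows from the same
bound on $\Z^D$. For (d), we write $P_rF(x)$ as the mean of $F$ at the
position of the walk stopped at its exit time. The mean squared displacement
of this walk is at most $2Dr$.
\end{proof}

\begin{alem}\label{lemPot}
For $z\in\Z^2\setminus\{0\}$, we have $0\leq w_z\leq1$ and $0<a(z)<\infty$.
Moreover $a(z)\to\infty$ as $|z|\to\infty$. For every $F\in\ell^2(\Z^2)$,
\[
\bigl(F(0)-F(z)\bigr)^2\leq2a(z)\sum_e(\nabla_eF)^2,
\]
where the sum runs over the unoriented edges of $\Z^2$.
\end{alem}

\begin{proof}
Let $\lambda(\xi)=4-2\cos\xi_1-2\cos\xi_2$. We integrate with respect to the
uniform probability measure on $[-\pi,\pi]^2$. We have
\[
w_z(r)=\int(1-\cos\xi\cdot z)\,e^{-r\lambda(\xi)},\qquad
2a(z)=\int\frac{|1-e^{i\xi\cdot z}|^2}{\lambda(\xi)},\qquad
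\sum_e(\nabla_eF)^2=\int\lambda\,|\widehat F|^2 .
\]
The first formula gives $w_z\geq0$, and $w_z\leq\bar k_r(0)\leq1$. Since
$1/\lambda$ is not integrable at $0$, the Riemann--Lebesgue lemma implies
that $a(z)\to\infty$. The last claim follows from Fourier inversion and the
Cauchy--Schwarz inequality.
\end{proof}

\end{document}
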